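\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\OOO}{\mathcal O}
\newcommand{\VVV}{\mathcal V}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\quot}{/\!\!/}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tdeg}{tdeg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
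\DeclareMathOperator{\Char}{char}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}
\title[The Smallest Linear Counterexample]{The Smallest Linear Counterexample to Hilbert's Fourteenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which \name{Hilbert}'s fourteenth problem for linear groups has a positive answer. In characteristic zero, all subgroups of $\GL_n$ have a finitely generated ring of invariants if and only if $n\leq 5$. The counterexample in six variables is the action of $\Ga^2$ generated by $N$ and $N^3+N^4$, where $N$ is a nilpotent \name{Jordan} block of size six.

We also describe the invariant ring of this action. We find an infinite system of generators, the \name{Hilbert} series, the finite generation ideal and a separating set of seven invariants. As an application we obtain a nilpotent Lie algebra of dimension eight whose enveloping algebra has a non-finitely generated center.
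\end{abstract}

\maketitle

\section{Introduction}
The classical way to understand a group $G\subset\GL(V)$ of linear transformations is to write down a finite list of invariant polynomials from which all others can be built. \name{Hilbert}'s fourteenth problem, in its form for linear groups, asks whether such a list always exists. It does if $G$ is reductive, and also if $G$ is the additive group $\Ga$ (\name{Weitzenb\"ock} \cite{We32}). In 1958 \name{Nagata} found a group acting on a space of dimension 32 for which it does not \cite{Na59}.

This raised the question of how many variables a counterexample needs. The number was lowered to 19 by \name{A'Campo-Neuen} \cite{AC94}, to 18 by \name{Steinberg} \cite{St97}, to 16 by \name{Mukai} \cite{Mu01}, to 13 by \name{Tanimoto} \cite{Ta04} and to 11 by \name{Freudenburg} \cite{Fr07}. (The well-known $\Ga$-actions of \name{Roberts} on $\AA^7$ \cite{Ro90} and of \name{Daigle} and \name{Freudenburg} on $\AA^5$ \cite{DaFr99} are not linear.) Very recently, \name{Tevelev} \cite{Te26} gave a counterexample for $\Ga^2$ in seven variables, and he showed that this group has none in five or fewer variables. Dimension six remained open. We settle this case and obtain the following result.

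\begin{thm*}
Let $\kk$ be a field of characteristic zero. The algebra $\kk[x_1,\dots,x_n]^G$ is finitely generated for all subgroups $G\subset\GL_n(\kk)$ if and only if $n\leq 5$.
\end{thm*}

The example is easy to write down. Let $N$ be the nilpotent \name{Jordan} block on $V=\kk^6$, and let $U\simeq\Ga^2$ be the group with Lie algebra $\kk N\oplus\kk(N^3+N^4)$. Its invariant ring $R\subset\kk[a_0,\dots,a_5]$ is the common kernel of the vector fields
\begin{align*}
D_1&=a_0\frac{\partial}{\partial a_1}+a_1\frac{\partial}{\partial a_2}+a_2\frac{\partial}{\partial a_3}+a_3\frac{\partial}{\partial a_4}+a_4\frac{\partial}{\partial a_5},\\
D_2&=a_0\frac{\partial}{\partial a_3}+(a_0+a_1)\frac{\partial}{\partial a_4}+(a_1+a_2)\frac{\partial}{\partial a_5}.
\end{align*}
In sections~\ref{six.sec} and \ref{proof.sec} we prove:
{\it
\begin{enumerate}
\item The ring $R$ is not Noetherian.
\item It is generated by one invariant of degree $6$ and three infinite series of invariants of degrees $2m+1$, $2m+2$ and $2m+5$, $m\geq0$.
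\end{enumerate}
}
\name{Dufresne} and \name{Kraft} \cite{DuKr15} showed that the spectrum of an invariant ring is algebraic outside a small closed subset, and they determined this subset for the example of \name{Roberts}. In section~\ref{quot.sec} we do the same for $V\quot U=\Spec R$.
{\it
\begin{enumerate}
\item[(c)] The complement of the algebraic locus of $V\quot U$ is a line. It meets the image of the quotient morphism in a single point.
\item[(d)] There is a separating morphism $V\to\AA^7$ given by invariants of degrees $1,2,\dots,7$.
\end{enumerate}
}
The example is minimal in three respects. There is no counterexample with fewer variables, and none for a group of smaller dimension. Moreover, $R$ has transcendence degree four, which is the least possible value for a connected unipotent linear group. These positive statements are the subject of section~\ref{five.sec}. In characteristic zero the essential case of the first one is \name{Tevelev}'s \cite[Theorem~6.1]{Te26}, so the main new result is (a).

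Let us compare with the closest earlier work. \name{Tevelev} proposed the pair $(N,N^2)$ as a candidate in six variables. Its invariant ring is the \name{Cox} ring of a weighted blow-up of $\mathbb P(3,4,5)$, and he conjectured that the effective cone of this surface has an irrational boundary ray \cite[Proposition~1.4 and Conjecture~1.5]{Te26}. We do not prove this conjecture. Our group is not normalized by the one-parameter group which rescales $N$, and it is this lack of homogeneity which produces the obstruction to finite generation. The general pattern of the proof is due to \name{Roberts} \cite{Ro90}: one constructs infinite series of invariants with prescribed leading terms, and shows that the leading term which would account for the whole series never occurs. Our description of $R$ by its initial forms is modeled on the treatment of his example by \name{Kuroda} \cite{Ku04} and in \cite{DuKr15}.

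\bigskip
\section{General Setup and Notation}\label{setup.sec}
\subsection*{Invariants}
Forming invariants commutes with extension of the base field, and finite generation is not affected by such an extension. So we assume that $\kk$ is algebraically closed. Passing to the \name{Zariski} closure, we only have to consider closed subgroups $G\subset\GL(V)$. From section~\ref{six.sec} on, $\Char\kk=0$.

We write $\OOO(V)^G$ for the ring of invariants and $\pi\colon V\to V\quot G:=\Spec\OOO(V)^G$ for the quotient morphism. The {\it null cone\/} is $\pi^{-1}(\pi(0))$. An invariant morphism $V\to\AA^r$ is {\it separating\/} if it has the same fibers on $\kk$-points as $\pi$. The {\it finite generation ideal\/} of a $\kk$-domain $R$ is
$$
\ff_R:=\{f\in R\mid R_f\text{ is finitely generated}\}\cup\{0\}.
$$
\name{Derksen} and \name{Kemper} proved that it is a radical ideal \cite[section~2.2]{DeKe08}. As in \cite{DuKr15}, the complement of its zero set in $\Spec R$ is called the {\it algebraic locus}.

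\subsection*{Initial forms}
Let $S=\bigoplus_{c\in\ZZ}S^c$ be a graded $\kk$-domain. For $0\neq f\in S$ let $\nu(f)$ be the smallest $c$ such that $f$ has a non-zero component in $S^c$, and let $\ini(f)$ be this component. We put $\nu(0):=\infty$. For a subalgebra $R\subset S$, the initial forms $\ini(f)$, $f\in R$, span a graded subalgebra $\ini(R)=\bigoplus_c\ini(R)^c$ of $S$.

Assume that $\nu\geq0$ on $R$. Then the $I_c:=\{f\in R\mid\nu(f)\geq c\}$ are ideals of $R$, we have $R/I_1\simeq\ini(R)^0$, and $I_c/I_{c+1}\simeq\ini(R)^c$ as modules over this domain.

\begin{lem}\label{criterion.lem}
Assume that $\nu\geq0$ on $R$ and that some $\ini(R)^c$ has infinite rank over $\ini(R)^0$. Then $R_f$ is not Noetherian for any $f\in R\setminus I_1$. In particular, $R$ is not Noetherian and $\ff_R\subset I_1$.
\end{lem}
\begin{proof}
The module $(I_c/I_{c+1})_f$ has infinite rank over the domain $(R/I_1)_f$. Hence the ideal $I_cR_f$ is not finitely generated.
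\end{proof}

\begin{exa}
The lemma applies to the algebra $\kk\oplus x\kk[x,y]$ of \cite[section~3]{DuKr15}, graded by the degree in $x$. The algebra of initial forms which we will meet in Theorem~\ref{main.thm} has the same shape.
\end{exa}

\bigskip
\section{At Most Five Variables}\label{five.sec}
In this section the characteristic is arbitrary. We use two known finiteness theorems. If a reductive group acts rationally on a finitely generated algebra, then the invariants are finitely generated (\name{Hilbert}, \name{Nagata} \cite{Na64}, \name{Haboush} \cite{Ha75}). And $\OOO(V)^{\Ga}$ is finitely generated for every representation $V$ of $\Ga$. The latter is \name{Weitzenb\"ock}'s theorem \cite{We32} in characteristic zero, and a recent result of \name{Bunnett} \cite[Theorem~1.1]{Bu26} in general. Together they cover all groups of dimension at most one.

\begin{thm}\label{five.thm}
\begin{enumerate}
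\item Let $U\subset\GL(V)$ be connected and unipotent. If $\tdeg_\kk\OOO(V)^U\leq3$, then $\OOO(V)^U$ is finitely generated.
\item If $\dim V\leq5$, then $\OOO(V)^G$ is finitely generated for every subgroup $G\subset\GL(V)$.
\end{enumerate}
\end{thm}

For transcendence degree at most two, (a) is contained in a theorem of \name{Zariski} \cite{Za54}.

\begin{proof}
(a) Put $R:=\OOO(V)^U$. Since $U$ is connected and has no non-trivial characters, every factor of a non-zero invariant is an invariant. If $R$ contains, up to scalars, at most one irreducible homogeneous polynomial, then $R$ is generated by at most one element. Otherwise choose two non-proportional ones, $f$ and $g$. The cone $\VVV(f,g)$ has codimension two, so there is a two-dimensional subspace $L\subset V$ which meets it only in $0$. Then $\OOO(L)$ is a finite module over $\kk[f|_L,g|_L]$. Therefore the image $R/\pp$ of the restriction map $R\to\OOO(L)$ is a finitely generated algebra of transcendence degree two.

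If $\pp=(0)$ we are done. If not, the homogeneous prime ideal $\pp$ contains an irreducible homogeneous polynomial $h$, and $hR=R\cap h\OOO(V)$ is prime. Dividing a domain of finite transcendence degree by a non-zero prime ideal lowers the transcendence degree. As $\tdeg_\kk R\leq 3$, this forces $\pp=hR$. By induction on the degree, $R$ is generated by $h$ and homogeneous lifts of homogeneous generators of $R/\pp$.
\par\smallskip
(b) Let $U$ be the unipotent radical of $G$. Since $G/U$ is reductive, it suffices to treat $U$, and we may assume that $U$ is non-trivial. If the general $U$-orbit has dimension at least two, then $\tdeg_\kk\OOO(V)^U\leq3$ and (a) applies. Otherwise choose a subgroup $U'\simeq\Ga$ of $U$. For general $v\in V$ the orbit $U'v$ is a curve, hence it is dense in $Uv$. Thus $\OOO(V)^U=\OOO(V)^{U'}$, which is finitely generated.
\end{proof}

\bigskip
\section{The Example in Six Variables}\label{six.sec}
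\subsection*{The action}
From now on $\Char\kk=0$. Let $V:=\kk[t]/(t^6)$, with general element $a_0+a_1t+\dots+a_5t^5$, and let $(s_1,s_2)\in U:=\Ga^2$ act by multiplication with
$$
\exp\bigl(s_1t+s_2(t^3+t^4)\bigr).
$$
This is the representation of the introduction, $N$ being multiplication by $t$. Put $R:=\OOO(V)^U$ and $x:=a_0$. Define polynomials $p_1,\dots,p_5$ in the quotients $a_i/x$ by
$$
\log\Bigl(1+\frac{a_1}{x}t+\dots+\frac{a_5}{x}t^5\Bigr)\equiv-\sum_{i=1}^5\frac{p_i}{i}\,t^i\pmod{t^6}.
$$
Then $\OOO(V)_x=\kk[x^{\pm1},p_1,\dots,p_5]$. In these coordinates $U$ fixes $x$, $p_2$, $p_5$, and it translates $(p_1,p_3,p_4)$ by $-(s_1,3s_2,4s_2)$. Hence $R_x=\kk[x^{\pm1},u,v,w]$ where
$$
u:=p_2,\qquad v:=p_3+\tfrac34(p_2^2-p_4),\qquad w:=p_5.
$$
Set $B:=\kk[u,v,w]$. For $P\in B$ we denote by $\deg P$ its total degree as a polynomial in $a_1/x,\dots,a_5/x$, and we put $B_{\leq d}:=\{P\in B\mid\deg P\leq d\}$. The function $x^dP$ is regular on $V$ exactly when $\deg P\leq d$. So the decomposition of $R$ into homogeneous components is
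$$
R=\bigoplus_{d\geq0}x^dB_{\leq d}\ \subset\ S:=\kk[x,u,v,w].
$$

\begin{defn}
The {\it weight\/} is the grading of $B$ given by
$$
\wt u=6,\qquad\wt v=10,\qquad\wt w=15.
$$
The {\it defect\/} is the grading of $S$ in which $x^dP$, with $P$ of pure weight, has defect $5d-\wt P$. The symbols $\nu$, $\ini$ and $I_c$ will always refer to the defect.
\end{defn}
Thus the initial form of $x^dP$ is $x^d$ times the component of $P$ of highest weight. The defect is compatible with the grading by powers of $x$, so $\ini(R)$ is spanned by the initial forms of homogeneous invariants.

\subsection*{Main results}
Put $q:=u^5-w^2$ and consider the following elements of $S$:
$$
x,\qquad\bar u:=x^2u,\qquad\bar w:=x^5w,\qquad\bar v:=x^2v,\qquad\bar q:=x^6q.
$$
Their defects are $5,4,10,0,0$, and they satisfy $\bar u^5-\bar w^2=x^4\bar q$. Let $A\subset S$ be the algebra which they generate. Its part of defect zero is the polynomial ring $\kk[\bar v,\bar q]$, and its part of positive defect is the ideal $(x,\bar u,\bar w)A$.

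\begin{thm}\label{main.thm}
We have $\ini(R)=\kk[\bar q]\oplus(x,\bar u,\bar w)A$.
\end{thm}

The proof occupies section~\ref{proof.sec}. We first draw the consequences.

\begin{cor}\label{nfg.cor}
The ring $R$ is not Noetherian. In particular, it is not finitely generated.
\end{cor}
\begin{proof}
By the theorem, $\nu\geq0$ on $R$, $\ini(R)^0=\kk[\bar q]$ and $\ini(R)^4=\bar u\,\kk[\bar v,\bar q]$. Now apply Lemma~\ref{criterion.lem}.
\end{proof}

Adding trivial summands to $V$ replaces $R$ by a polynomial ring over $R$, so we get a counterexample in each dimension $n\geq6$. Together with Theorem~\ref{five.thm}(b) this proves the theorem stated in the introduction.

\begin{cor}\label{gen.cor}
There are homogeneous invariants $\Delta$ and $\xi_m,\eta_m,\zeta_m$, $m\geq0$, of degrees $6$ and $2m+1$, $2m+2$, $2m+5$, with initial forms $\bar q$ and $x\bar v^m$, $\bar u\bar v^m$, $\bar w\bar v^m$. Any such system generates $R$. The \name{Hilbert} series of $R$ is
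$$
\frac{1+T^5}{(1-T)(1-T^2)^2(1-T^6)}-\frac{T^2}{(1-T^2)(1-T^6)}.
$$
\end{cor}
\begin{proof}
The listed initial forms generate $\ini(R)$. Hence we can raise the value of $\nu$ on a homogeneous invariant of degree $d$ by subtracting a polynomial in the given invariants which is homogeneous of the same degree. The process ends with $0$, because $\nu\leq5d$ on the non-zero elements of $x^dB$. The algebras $R$ and $\ini(R)$ have the same \name{Hilbert} series. The first fraction is the series of $A$, which is free over the polynomial ring $\kk[x,\bar u,\bar v,\bar q]$ with basis $1,\bar w$. The second is the series of $\bar v\,\kk[\bar v,\bar q]$.
\end{proof}

\begin{cor}\label{lie.cor}
There is a nilpotent Lie algebra of dimension $8$ such that the center of its enveloping algebra is not finitely generated.
\end{cor}
\begin{proof}
Let $\lieg:=(\kk D_1\oplus\kk D_2)\ltimes V^*$, with $V^*$ an abelian ideal. Its symmetric algebra is the polynomial ring $\OOO(V)[D_1,D_2]$, on which $a_i\in V^*$ acts as $-\sum_jD_j(a_i)\,\partial/\partial D_j$. The matrix $(D_j(a_i))$ has rank two. So the $V^*$-invariants are $\OOO(V)$, and the $\lieg$-invariants are $R$. Symmetrization maps the $\lieg$-invariants bijectively onto the center of the enveloping algebra, and it is multiplicative on $\OOO(V)$.
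\end{proof}

For nilpotent Lie algebras of dimension at most seven these centers have been described explicitly by \name{Ooms} \cite{Oo12}.

\bigskip
\section{Proof of Theorem~\ref{main.thm}}\label{proof.sec}
We have to compare two functions on $B$, the degree and the weight. The idea is to find formal coordinates in which both can be read off from monomials.

\subsection*{Expansion at infinity}
Introduce variables $z_1,\dots,z_5$ by
$$
1+\frac{a_1}{x}t+\dots+\frac{a_5}{x}t^5=\prod_{j=1}^5(1-z_jt).
$$
Then $a_i/x$ is, up to sign, the $i$th elementary symmetric function $e_i$ of the $z_j$, and
$$
p_i=z_1^i+\alpha_i,\qquad\alpha_i:=z_2^i+\dots+z_5^i.
$$
We have $e_i=z_1e'_{i-1}+e'_i$ where the $e_i'$ are the elementary symmetric functions of $z_2,\dots,z_5$. The leading terms $z_1e'_0,\dots,z_1e'_4$ are algebraically independent. This gives the classical fact that the total degree of a polynomial in the $e_i$ equals its degree in $z_1$. Hence $\deg$ is the restriction to $B$ of the $z_1$-degree on the field of \name{Laurent} series
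$$
K:=\kk(z_2,\dots,z_5)(\!(z_1^{-1})\!),
$$
and we denote the latter by $\deg$ as well.

\begin{lem}\label{coord.lem}
There are elements $z,g,b\in K$ of degrees $1,2,-4$, with leading terms algebraically independent over $\kk$, such that
\begin{equation}\label{coord.eq}
u=z^2\Bigl((1+b)^2+\tfrac43\,gz^{-4}\Bigr)^{1/2},\qquad v=g+z^3,\qquad w=z^5.
\end{equation}
Here the square root is the power series in $b$ and $gz^{-4}$ with constant term $1$.
\end{lem}
\begin{proof}
Put $z:=z_1(1+\alpha_5z_1^{-5})^{1/5}$, so that $z^5=w$. We write $O(z^n)$ for an element of degree $\leq n$. Since $z^i=z_1^i+O(z^{i-5})$, we have $p_i=z^i+\alpha_i+O(z^{-1})$ for $i\leq4$. Define
$$
g:=v-z^3=(p_3-z^3)+\tfrac34(p_2^2-p_4)=\tfrac32\alpha_2z^2+O(z).
$$
Then
$$
u^2-\tfrac43g=p_4-\tfrac43(p_3-z^3)=z^4+(\alpha_4-\tfrac43\alpha_3)+O(z^{-1}).
$$
So $u^2-\frac43g=z^4(1+b)^2$ for an element $b=\frac12(\alpha_4-\frac43\alpha_3)z^{-4}+O(z^{-5})$. Both sides of the first equation in \eqref{coord.eq} now have the same square and the same leading term, hence they are equal. The leading terms of $z,g,b$ are algebraically independent because $z_1,\alpha_2,\alpha_3,\alpha_4$ are.
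\end{proof}

Substituting \eqref{coord.eq}, each $P\in B$ becomes a polynomial in $z$ whose coefficients are power series in $b$ and $gz^{-4}$. We call the result the {\it expansion\/} of $P$ and write it as
$$
P=\sum c_{n,m,l}\,z^ng^mb^l,\qquad c_{n,m,l}\in\kk,\quad n\in\ZZ,\quad m,l\geq0.
$$
Since $b$ and $gz^{-4}$ have negative degree, only finitely many terms have degree above a given bound. By Lemma~\ref{coord.lem} the leading terms of those of highest degree cannot cancel. Therefore the expansion is unique, and
\begin{equation}\label{deg.eq}
\deg P=\max\{n+2m-4l\mid c_{n,m,l}\neq0\}.
\end{equation}
We give the term $z^ng^mb^l$ the {\it weight\/} $3n+10m$. Note that $gz^{-4}$ has weight $-2$, and that the two summands of $v=g+z^3$ have weights $10$ and $9$.

\subsection*{Standard monomials}
The ring $\kk[u,w]$ is free over $\kk[u,q]$ with basis $1,w$. Hence $B$ has a basis consisting of the {\it standard monomials}
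$$
\mu=u^iw^jv^mq^l,\qquad i,m,l\geq0,\quad j\in\{0,1\}.
$$
The {\it type\/} of $\mu$ is the triple $(n,m,l)$ with $n:=2i+5j+10l$. It determines $\mu$. A triple $(n,m,l)$ with $m,l\geq0$ is a type if and only if $n-10l$ lies in the semigroup generated by $2$ and $5$, that is,
\begin{equation}\label{type.eq}
n-10l\in\{0,2,4,5,6,7,\dots\}.
\end{equation}
We have $\wt\mu=3n+10m$, and \eqref{coord.eq} shows that the expansion of $\mu$ is
\begin{equation}\label{exp.eq}
\mu=\varphi_\mu(b)\,\bigl(z^ng^m+m\,z^{n+3}g^{m-1}\bigr)+(\text{terms of weight}\leq\wt\mu-2),
\end{equation}
where
$$
\varphi_\mu(b):=(1+b)^i\bigl((1+b)^5-1\bigr)^l=5^lb^l+(\text{higher powers of }b).
$$
The two summands in the bracket of \eqref{exp.eq} have weights $\wt\mu$ and $\wt\mu-1$. Among the terms of weight $\wt\mu$, the one of largest degree is $z^ng^mb^l$. We denote its degree by
$$
e(\mu):=n+2m-4l=2i+5j+2m+6l.
$$
For $d=e(\mu)+a$ we have
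\begin{equation}\label{basis.eq}
x^d\mu=x^a\bar u^i\bar w^j\bar v^m\bar q^l,\qquad5d-\wt\mu=5a+4i+10j.
\end{equation}
So the elements $x^d\mu$ with $d\geq e(\mu)$ form a basis of $A$.

\subsection*{The obstruction}
The next lemma is the heart of the proof. Part (b) rests on the fact that $3$ is missing from the list \eqref{type.eq}.

\begin{lem}\label{obstruction.lem}
Write $0\neq P\in B_{\leq d}$ as a linear combination of standard monomials, and let $\mu$ be one of maximal weight among those which occur.
\begin{enumerate}
\item We have $e(\mu)\leq d$.
\item If $\mu=v^mq^l$ with $m>0$, then $e(\mu)<d$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $(n,m,l)$ be the type of $\mu$. Among the standard monomials of $P$ with a type of the form $(n,m,l')$ let $\mu'$ be the one with the smallest $l'$. Since $\wt\mu$ is maximal, \eqref{exp.eq} shows that $\mu'$ is the only monomial of $P$ which contributes to the term $z^ng^mb^{l'}$. So this term occurs in the expansion of $P$, and \eqref{deg.eq} gives $d\geq e(\mu')\geq e(\mu)$.
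\par\smallskip
(b) Here $\mu$ has type $(10l,m,l)$. Suppose that $d=e(\mu)=2m+6l$. Let $c(b)\in\kk[\![b]\!]$ be the coefficient of $z^{10l+3}g^{m-1}$ in the expansion of $P$. The corresponding terms have weight $\wt\mu-1$. By \eqref{exp.eq}, only two kinds of monomials of $P$ can contribute to $c(b)$.

The first kind has type $(10l,m,l')$. Then $l'\leq l$ by \eqref{type.eq}, and $l'\geq l$ by (a). So $\mu$ is the only monomial of this kind. It contributes a non-zero multiple of $m\,\varphi_\mu(b)$, which has order exactly $l$ in $b$.

The second kind has type $(10l+3,m-1,l')$ and contributes a series of order exactly $l'$. By \eqref{type.eq} we have $l'<l$.

The orders of all these contributions are distinct and at most $l$. Hence $c(b)$ is non-zero of order at most $l$, and \eqref{deg.eq} gives
$$
\deg P\geq(10l+3)+2(m-1)-4l=d+1,
$$
a contradiction.
\end{proof}

\subsection*{Construction of invariants}
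In positive defect there is no obstruction.

\begin{lem}\label{lift.lem}
Let $\mu$ be a standard monomial with $e(\mu)\leq d$ and $\wt\mu<5d$. Then $B_{\leq d}$ contains an element of the form $\mu+(\text{monomials of smaller weight})$.
\end{lem}
\begin{proof}
By \eqref{basis.eq} we even have $\wt\mu\leq5d-4$. Let $\Theta$ be the set of triples $(n,m,l)$, with $n\in\ZZ$ and $m,l\geq0$, such that
$$
n+2m-4l>d\qquad\text{and}\qquad3n+10m<\wt\mu.
$$
For such a triple we find
$$
2(n-10l)=5(n+2m-4l)-(3n+10m)\geq5(d+1)-(5d-5)=10.
$$
Thus $n\geq10l+5$. It follows that $\Theta$ is finite and, by \eqref{type.eq}, that each $\tau\in\Theta$ is the type of a standard monomial $\mu_\tau$. We have $\wt\mu_\tau<\wt\mu$.

In the expansion of $\mu$, the terms of weight $\wt\mu$ have degree at most $e(\mu)\leq d$. So every term of degree $>d$ in the expansion of $\mu$ or of a $\mu_\tau$ has its exponent in $\Theta$. Order $\Theta$ by decreasing weight, and triples of equal weight by increasing $l$. By \eqref{exp.eq}, the square matrix which lists the coefficients of the $\mu_\tau$ at the exponents in $\Theta$ is triangular, with powers of $5$ on the diagonal. Hence there are $c_\tau\in\kk$ such that the expansion of $P:=\mu-\sum_\tau c_\tau\mu_\tau$ has no term with exponent in $\Theta$. Then $\deg P\leq d$ by \eqref{deg.eq}.
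\end{proof}

It remains to find the invariant with initial form $\bar q$. We record the first members of the three series at the same time.

\begin{lem}\label{explicit.lem}
The following elements belong to $R$ and have the initial forms listed in Corollary~\ref{gen.cor}:
\begin{gather*}
\xi_0=x,\qquad\eta_0=x^2u,\qquad\zeta_0=x^5w,\\
\xi_1=x^3v,\qquad\eta_1=x^4(uv-w),\qquad\zeta_1=x^7(vw-u^4),\\
\Delta=x^6\bigl(u^5-w^2-\tfrac{10}3u^2(uv-w)+\tfrac{20}9(vw-u^4)\bigr).
\end{gather*}
\end{lem}
\begin{proof}
The initial forms are read off from the weights. To find the degrees, put $\alpha:=\alpha_2$. Then $u=z_1^2+\alpha$, $v=z_1^3+\frac32\alpha z_1^2+\beta$ and $w=z_1^5+\alpha_5$, where $\beta$ does not involve $z_1$. Therefore
\begin{align*}
uv-w&=\tfrac32\alpha z_1^4+\alpha z_1^3+O(z^2),\\
vw-u^4&=\tfrac32\alpha z_1^7+O(z^6),\\
u^5-w^2&=5\alpha z_1^8+O(z^6).
\end{align*}
In $x^{-6}\Delta$ the coefficient of $\alpha z_1^8$ is $5-\frac{10}3\cdot\frac32=0$, and that of $\alpha z_1^7$ is $-\frac{10}3+\frac{20}9\cdot\frac32=0$. So $\deg(x^{-6}\Delta)\leq6$.
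\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $0\neq P\in B_{\leq d}$. By Lemma~\ref{obstruction.lem}(a), the initial form of $x^dP$ is a linear combination of basis elements \eqref{basis.eq} of $A$. By Lemma~\ref{obstruction.lem}(b), none of them is of the form $\bar v^m\bar q^l$ with $m>0$. Hence $\ini(R)\subset\kk[\bar q]\oplus(x,\bar u,\bar w)A$. Conversely, every basis element of positive defect is the initial form of a homogeneous invariant by Lemma~\ref{lift.lem}, and $\bar q^{\,l}=\ini(\Delta^l)$ by Lemma~\ref{explicit.lem}.
\end{proof}

\begin{rem}
The following picture motivated the proof, but is not needed for it. For a fixed non-zero value of $\bar q$, the equation $\bar u^5-\bar w^2=x^4\bar q$ defines the non-rational surface singularity attached to the hyperbolic triangle group $(2,4,5)$. Its top local cohomology ends in defect $20-(4+10+5)=1$. This is the defect of the term which appears in Lemma~\ref{obstruction.lem}(b), and Lemma~\ref{lift.lem} reflects the vanishing in higher defects. The missing element $\bar v$ is analogous to the quasimodular form $E_2$, whose absence for a cocompact Fuchsian group makes the ring of quasimodular forms non-finitely generated (\name{Ouled Azaiez} \cite{OA08}).
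\end{rem}

\begin{rem}
Lemma~\ref{obstruction.lem}(b) uses that $m\neq0$ in $\kk$. In positive characteristic a linear counterexample still needs at least six variables, by Theorem~\ref{five.thm}, but we do not know whether six are enough.
\end{rem}

\bigskip
\section{The Quotient}\label{quot.sec}
We keep the invariants of Lemma~\ref{explicit.lem}. Note that $\xi_0=a_0$ and $\eta_0=a_1^2-2a_0a_2$.

\begin{prop}\label{quot.prop}
\begin{enumerate}
\item We have $\ff_R=I_1=\sqrt{(\xi_0,\eta_0)}$ and $R=\kk[\Delta]\oplus\ff_R$. Hence the algebraic locus of $V\quot U$ is covered by two affine varieties, and its complement $\Lambda$ is isomorphic to $\AA^1$.
\item The null cone is $\pi^{-1}(\Lambda)=\VVV(a_0,a_1)$. In particular, $\Lambda$ meets the image of $\pi$ only in $\pi(0)$.
\item The morphism $(\xi_0,\eta_0,\xi_1,\eta_1,\zeta_0,\Delta,\zeta_1)\colon V\to\AA^7$ is separating.
\end{enumerate}
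\end{prop}

Let $R'\subset R$ be the subalgebra generated by these seven invariants.

\begin{lem}\label{local.lem}
\begin{enumerate}
\item $I_{11}\subset(\xi_0,\eta_0,\zeta_0)R$.
\item $R_h=R'_h$ for $h=\xi_0$ and for $h=\eta_0$.
\end{enumerate}
\end{lem}
\begin{proof}
In both parts we take a homogeneous invariant $f$, write $\ini(f)$ in the basis \eqref{basis.eq}, and use descending induction on $\nu(f)$ as in Corollary~\ref{gen.cor}.
\par\smallskip
(a) If $\nu(f)\geq11$, then each basis element in $\ini(f)$ has $a+i+j\geq2$. So it is the product of $x$, $\bar u$ or $\bar w$ with a basis element of positive defect, and therefore it is the initial form of a homogeneous element of $(\xi_0,\eta_0,\zeta_0)R$. Subtracting a combination of these elements raises $\nu(f)$.
\par\smallskip
(b) Grade $S$ in yet another way, by giving $x,u,v,w$ the degrees $-1,2,4,5$, and let $\rho(f)$ be the largest degree of a component of $f$. The basis element \eqref{basis.eq} is homogeneous of degree $2m+4l-a$ for this grading. By inspection, $\rho$ takes the same value on each of the seven generators of $R'$ as on its initial form.

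Fix $r\geq0$. We claim that $f\in R'$ whenever $\rho(f)\leq r$ and $\nu(f)\geq10r$. Indeed, each basis element in $\ini(f)$ then satisfies $2m\leq a+r$ and $a+i+j\geq r$, hence $m\leq a+i+j$. So it is a product of factors taken from $x,\bar u,\bar w,x\bar v,\bar u\bar v,\bar w\bar v,\bar q$. The corresponding product of generators of $R'$ has the same initial form and satisfies $\rho\leq r$. Subtracting a combination of these products raises $\nu(f)$ and preserves the condition $\rho(f)\leq r$. This proves the claim.

Now let $f$ be arbitrary. We have $\rho(h^kf)\leq\rho(f)$ and $\nu(h^kf)\geq4k$, and so $h^kf\in R'$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{quot.prop}]
(a) By Theorem~\ref{main.thm} we have $R=\kk[\Delta]\oplus I_1$ and $I_1=I_4$. Thus $I_1$ is prime, and $I_1^3\subset I_{12}\subset(\xi_0,\eta_0,\zeta_0)$ by Lemma~\ref{local.lem}(a). The definition of $\Delta$ gives the relation
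$$
\zeta_0^2=\eta_0^5-\xi_0^4\Delta-\tfrac{10}3\,\xi_0^2\eta_0^2\eta_1+\tfrac{20}9\,\xi_0^3\zeta_1.
$$
It follows that $I_1=\sqrt{(\xi_0,\eta_0)}$. The radical ideal $\ff_R$ contains $\xi_0$ and $\eta_0$ by Lemma~\ref{local.lem}(b), and it is contained in $I_1$ by Lemma~\ref{criterion.lem}.
\par\smallskip
(b) By (a), $\pi^{-1}(\Lambda)=\VVV(\xi_0,\eta_0)=\VVV(a_0,a_1)$. If we give $a_i$ the index $i$, then $p_i$ is homogeneous of index $i$. The formula for $\Delta$ shows that each of its monomials $a_{i_1}\cdots a_{i_6}$ has $i_1+\dots+i_6\leq10$, and so contains $a_0$ or $a_1$. Hence $\Delta$ vanishes on $\VVV(a_0,a_1)$, and this subspace is mapped to $\pi(0)$.
\par\smallskip
(c) Suppose that the seven invariants agree at two points of $V$. If $\xi_0$ or $\eta_0$ is non-zero there, then all invariants agree at these points, by Lemma~\ref{local.lem}(b). Otherwise $I_1$ vanishes at both points, and the same conclusion follows from $R=\kk[\Delta]\oplus I_1$.
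\end{proof}

\end{document}
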